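# Forests are the least connected bridge-addable class

Claude

*Autonomous unpublished manuscript*

**Abstract.** A class of graphs on $\{1,\dots,n\}$ is bridge-addable if it is closed under adding an edge between two components. Chapuy and Perarnau proved that a uniformly random member of such a class is connected with probability at least $e^{-1/2}-o(1)$. We prove the exact form of this theorem, conjectured by Balister, Bollobás and Gerke and by Addario-Berry, McDiarmid and Reed: for every $n$, the class of all forests minimises the probability of being connected. We also show that it is the only minimiser, and that its number of components is the largest possible in the likelihood-ratio order. The proof gives an explicit way to grow a random forest edge by edge so that it is uniformly distributed at every step.

## 1. Introduction

All graphs are finite, simple and labelled, and $\kappa(G)$ is the number of components of $G$. A set $\mathcal G$ of graphs on $[n]=\{1,\dots,n\}$ is *bridge-addable* if $G+uv\in\mathcal G$ whenever $G\in\mathcal G$ and $u,v$ lie in different components of $G$. We do not assume closure under isomorphism.

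Let $\mathcal F_n$ be the set of forests on $[n]$, and let $\mathcal F_{n,k}$ be the set of those with $k$ components. Write $f_n=|\mathcal F_n|$ and $f_{n,k}=|\mathcal F_{n,k}|$. A uniformly random forest $F_n\in\mathcal F_n$ is connected with probability
$$p_n=n^{n-2}/f_n,$$
and Rényi [16] proved that $p_n\to e^{-1/2}$.

### Previous results

Let $G$ be a uniformly random member of a non-empty bridge-addable class on $[n]$. McDiarmid, Steger and Welsh [12] proved that $G$ is connected with probability at least $e^{-1}$, and they conjectured [13] the bound $e^{-1/2}-o(1)$. Balister, Bollobás and Gerke [2] obtained $e^{-0.7983}-o(1)$, and Norin [14] obtained $e^{-2/3}-o(1)$. Addario-Berry, McDiarmid and Reed [1], and independently Kang and Panagiotou [6], proved the conjecture for *bridge-alterable* classes, which are also closed under deleting bridges.

Chapuy and Perarnau [4] proved the conjecture in general. They showed that for each fixed $k\ge0$,
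$$\Pr(\kappa(G)\le k+1)\ \ge\ \Pr(\mathrm{Poisson}(1/2)\le k)-o(1).$$
Their proof uses compactness and gives no explicit error term. In [5] they described the local structure of asymptotically extremal classes.

The stronger conjecture that
$$\Pr(G\text{ is connected})\ \ge\ p_n\qquad\text{for every }n \tag{1}$$
appears in [3, Conjecture 1.2] and [1, Conjecture 5.1]; see also [10, Conjecture 6.2] and [11, Conjecture 1.2]. To our knowledge it has remained open even for bridge-alterable classes. For those classes McDiarmid [11] proved the lower bound $\min\{p_t:0.48n\le t\le n\}$.

### New results

We prove (1), in a stronger form.

**Theorem 1.** *Let $\mathcal G$ be a non-empty bridge-addable class on $[n]$, and let $g_k$ be the number of its members with exactly $k$ components. Then*
$$\frac{g_1}{f_{n,1}}\ \ge\ \frac{g_2}{f_{n,2}}\ \ge\ \cdots\ \ge\ \frac{g_n}{f_{n,n}}. \tag{2}$$
*Consequently, if $G$ is uniform in $\mathcal G$ and $1\le k<n$, then*
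$$\Pr(\kappa(G)\le k)\ \ge\ \Pr(\kappa(F_n)\le k), \tag{3}$$
*with equality if and only if $\mathcal G=\mathcal F_n$. In particular, (1) holds.*

**Corollary 2.** *In the setting of Theorem 1:*

1. *$g_2\le \dfrac{(n-1)(n+6)}{2n^2}\,g_1$.*
2. *$\Pr(G\text{ is connected})\ge p_n=e^{-1/2}\bigl(1-\frac{5}{2n}+O(n^{-2})\bigr)$.*
3. *$\Pr(G\text{ is connected})\ge 8/19$ for every $n$, with equality only for $\mathcal G=\mathcal F_4$.*

Part 1 is the sharp form of the main estimate $g_2\le(\frac12+o(1))g_1$ of [4]. Part 3 replaces the universal constant $e^{-1}$ of [12] by the best possible one.

Theorem 1 follows from an exact double count.

**Theorem 3.** *Let $1\le k<n$. There are positive weights $w(F,e)$, for $F\in\mathcal F_{n,k}$ and $e\in E(F)$, and positive constants $D=D(n,k)$ and $U=U(n,k)$, such that*
$$\sum_{e\in E(F)}w(F,e)=D\quad\text{for all }F\in\mathcal F_{n,k},$$
$$\sum_{e}w(F'+e,e)=U\quad\text{for all }F'\in\mathcal F_{n,k+1}.$$
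*The second sum is over all edges $e$ joining two components of $F'$.*

In the language of Sperner theory [7], Theorem 3 shows that $\mathcal F_n$, ordered by inclusion, has the normalized matching property. Section 5 deduces a monotone coupling of uniform random forests and a version of Theorem 1 for non-uniform distributions.

The use of weighted double counting for this problem, and the reduction to classes of forests, are due to Balister, Bollobás and Gerke [2]; see also [14]. Our contribution is a choice of weights that loses nothing. Section 2 defines an edge weight on a single tree using products along paths, with factors depending on subtree sizes. This is in the spirit of the rule of Luczak and Winkler [8] for growing a uniform rooted tree one leaf at a time. It settles the case $k=1$. Section 3 then balances the contributions of different components.

## 2. An edge weight on trees

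Let $T$ be a tree with root $\rho$, and write $|T|$ for its number of vertices. For a vertex $v$, let $s_v$ be the number of descendants of $v$, including $v$ itself. A *sibling* of $v$ is another vertex with the same parent. For $v\ne\rho$, put
$$\gamma(v)=1+\frac{2}{s_v}+2\sum_{u\text{ sibling of }v}\frac{s_u}{s_u+s_v}.$$
If $\rho=v_0,v_1,\dots,v_\ell=v$ is the path from the root to $v$, put
$$\Pi_{T,\rho}(v)=\gamma(v_1)\gamma(v_2)\cdots\gamma(v_\ell).$$
In particular $\Pi_{T,\rho}(\rho)=1$. If $c$ is a child of $\rho$ and $v$ lies in the subtree $T_c$ of descendants of $c$, then
$$\Pi_{T,\rho}(v)=\gamma(c)\,\Pi_{T_c,c}(v). \tag{4}$$

The next two lemmas show that two different sums of these products do not depend on the shapes of the trees involved.

**Lemma 4.** *For every rooted tree $(T,\rho)$, we have $\sum_{v\in V(T)}\Pi_{T,\rho}(v)=|T|^2$.*

*Proof.* We use induction on $|T|$. Let the children of $\rho$ be $c_1,\dots,c_d$, where $d\ge 0$, and let their subtrees have orders $a_1,\dots,a_d$. By (4) and induction, the sum equals
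$$
1+\sum_i\gamma(c_i)a_i^2
=1+\sum_i a_i^2+2\sum_i a_i+2\sum_{i<j}\frac{a_i^2a_j+a_j^2a_i}{a_i+a_j}.
$$
The last fraction is $a_ia_j$, so the total is $(1+\sum_i a_i)^2=|T|^2$. ∎

For vertex-disjoint trees $R,S$ and vertices $u\in V(R)$, $v\in V(S)$, let $R+S+uv$ be the tree obtained by joining them with the edge $uv$.

**Lemma 5.** *Let $R,S$ be vertex-disjoint trees of orders $r,s$. Fix $\rho\in V(R)$ and $v\in V(S)$. Then*
$$\sum_{u\in V(R)}\Pi_{R+S+uv,\,\rho}(v)=r+\frac{2r^2}{s}.$$

*Proof.* We use induction on $r$. Root $R$ at $\rho$. Let the children of $\rho$ in $R$ be $c_1,\dots,c_d$, where $d\ge0$, and let their subtrees $R_1,\dots,R_d$ have orders $a_1,\dots,a_d$.

If $u=\rho$, then $v$ is a child of the root, with $s$ descendants and with siblings $c_1,\dots,c_d$. This term contributes
$$1+\frac2s+\sum_i\frac{2a_i}{a_i+s}. \tag{5}$$

If $u\in V(R_i)$, then $c_i$ has $a_i+s$ descendants in $R+S+uv$, and $\gamma(c_i)$ is the same for all such $u$. By (4) and induction, these terms together contribute
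$$\Bigl(1+\frac{2}{a_i+s}+\sum_{j\ne i}\frac{2a_j}{a_i+a_j+s}\Bigr)\cdot\frac{a_i(s+2a_i)}{s}. \tag{6}$$

Add (5) and the expressions (6) for all $i$. For each $i$, the two terms with denominator $a_i+s$ combine to give
$$\frac{2a_i}{a_i+s}\Bigl(1+\frac{s+2a_i}{s}\Bigr)=\frac{4a_i}{s}.$$
For each pair $i<j$, the two terms with denominator $a_i+a_j+s$ combine to give
$$\frac{2a_ia_j}{a_i+a_j+s}\cdot\frac{(s+2a_i)+(s+2a_j)}{s}=\frac{4a_ia_j}{s}.$$
The remaining terms are $1+2/s+\sum_i(a_i+2a_i^2/s)$. The total is therefore
$$1+\sum_i a_i+\frac2s\Bigl(1+\sum_i a_i^2+2\sum_i a_i+2\sum_{i<j}a_ia_j\Bigr)=r+\frac{2r^2}{s}.\qquad ∎$$

We now average over the root. Let $T$ be an unrooted tree and let $e\in E(T)$. For $\rho\in V(T)$, let $e_\rho$ be the endpoint of $e$ farther from $\rho$. Define
$$\theta(T,e)=\frac{1}{2|T|}\sum_{\rho\in V(T)}\bigl(\Pi_{T,\rho}(e_\rho)+1\bigr)>0.$$

**Proposition 6.** *For every tree $T$ of order $m$,*
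$$\sum_{e\in E(T)}\theta(T,e)=\frac{m^2+m-2}{2}. \tag{7}$$
*For all vertex-disjoint trees $R,S$ of orders $r,s$,*
$$\sum_{u\in V(R)}\sum_{v\in V(S)}\theta(R+S+uv,\,uv)=r^2+s^2. \tag{8}$$

*Proof.* For fixed $\rho$, the map $e\mapsto e_\rho$ is a bijection from $E(T)$ to $V(T)\setminus\{\rho\}$. Lemma 4 therefore gives
$$\sum_{e\in E(T)}\bigl(\Pi_{T,\rho}(e_\rho)+1\bigr)=(m^2-1)+(m-1).$$
Summing over $\rho$ and dividing by $2m$ proves (7).

For (8), we sum $\Pi_{R+S+uv,\rho}((uv)_\rho)+1$ over all triples $(u,v,\rho)$. If $\rho\in V(R)$, then $(uv)_\rho=v$. There are $rs$ choices of such a pair $(\rho,v)$, so by Lemma 5 the corresponding $\Pi$-terms sum to $r^2s+2r^3$. By symmetry, those with $\rho\in V(S)$ sum to $rs^2+2s^3$. The constant terms sum to $rs(r+s)$. Hence the left side of (8) is
$$\frac{2rs(r+s)+2(r^3+s^3)}{2(r+s)}=r^2+s^2.\qquad ∎$$

For example, on four vertices $\theta$ takes the values $3,3,3$ on a star and $\frac72,2,\frac72$ along a path.

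Proposition 6 already proves Theorem 3 for $k=1$. Take $w(T,e)=\theta(T,e)+2$. Since $r^2+s^2+2rs=n^2$ when $r+s=n$, we obtain
$$D(n,1)=\frac{(n-1)(n+6)}2,\qquad U(n,1)=n^2. \tag{9}$$

## 3. Balancing the component sizes

For general $k$ we use a weight of the form $P\theta+Q$, where $P$ and $Q$ depend on the orders of the components that do not contain the edge. For a vector $x$, let $x^{(i)}$ be obtained by deleting coordinate $i$, and let $x^{(ij)}$ be obtained by deleting coordinates $i$ and $j$.

**Proposition 7.** *Let $1\le k<n$. There are symmetric polynomials $P,Q$ in $k-1$ variables, positive at all non-negative arguments, and constants $U,D$ with the following properties. For every $x\in\mathbb R^{k+1}$ with coordinate sum $n$,*
$$\sum_{i<j}\Bigl[(x_i^2+x_j^2)\,P(x^{(ij)})+x_ix_j\,Q(x^{(ij)})\Bigr]=U. \tag{10}$$
*For every $x\in\mathbb R^{k}$ with coordinate sum $n$,*
$$\sum_{i}\Bigl[\frac{x_i^2+x_i-2}{2}\,P(x^{(i)})+(x_i-1)\,Q(x^{(i)})\Bigr]=D. \tag{11}$$

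*Proof.* **Step 1: definition.** Set $y_{-2}=y_{-1}=0$ and $y_0=1$. For $0\le d\le k-2$, set
$$y_{d+1}=(n+k+3d+4)\,y_d-2d(2n+k+d+1)\,y_{d-1}+4nd(d-1)\,y_{d-2}. \tag{12}$$
Put $A_t=y_{k-1-t}$ for $0\le t\le k+1$, so that $A_k=A_{k+1}=0$. For $0\le t\le k$, put
$$B_t=(k-t)A_t-n(k-t-1)A_{t+1}. \tag{13}$$
Let $\sigma_t$ denote the elementary symmetric polynomial of degree $t$. As usual, $\sigma_0=1$, and $\sigma_t=0$ if $t$ exceeds the number of variables. Define
$$P=\sum_{t=0}^{k-1}(t+1)!\,A_t\,\sigma_t,\qquad Q=2\sum_{t=0}^{k-1}t!\,B_t\,\sigma_t.$$
For $k=1$ this gives $P=1$ and $Q=2$, as in Section 2.

**Step 2: positivity.** Let $z_d=y_d-2d\,y_{d-1}$ for $-1\le d\le k-1$, so that $z_{-1}=0$ and $z_0=1$. Substitution shows that (12) is equivalent to
$$z_{d+1}=(n+k+d+2)z_d-2nd\,z_{d-1}+2d\,y_{d-1}.$$
Hence, for $0\le d\le k-2$,
$$
\begin{aligned}
z_{d+1}-nz_d&=(k-d+2)z_d+2d(z_d-nz_{d-1})+2d\,y_{d-1},\\
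y_{d+1}-ny_d&=(z_{d+1}-nz_d)+2y_d+2d(y_d-ny_{d-1}).
\end{aligned}
$$
The second identity uses only the definition of $z_d$. The inequalities
$$z_d>nz_{d-1}\ge0\qquad\text{and}\qquad y_d>ny_{d-1}\ge0$$
hold for $d=0$, and the two identities carry them from $d$ to $d+1$. So they hold for $0\le d\le k-1$.

Thus for $0\le t\le k-1$ we have $A_t>nA_{t+1}\ge0$, and also
$$B_t=A_t+(k-t-1)(A_t-nA_{t+1})>0.$$
It follows that $P$ and $Q$ are positive at all non-negative arguments.

**Step 3: identities for symmetric polynomials.** Let $x\in\mathbb R^N$ have coordinate sum $n$, and abbreviate $\sigma_t(x)$ to $\sigma_t$. Counting how often each monomial occurs gives
$$
\begin{aligned}
\sum_i\sigma_t(x^{(i)})&=(N-t)\sigma_t,\\
\sum_i x_i\,\sigma_t(x^{(i)})&=(t+1)\sigma_{t+1},\\
\sum_{i<j}x_ix_j\,\sigma_t(x^{(ij)})&=\binom{t+2}{2}\sigma_{t+2}.
\end{aligned}
$$
Expanding the product $\sigma_1\sigma_{t+1}=n\sigma_{t+1}$ gives
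$$\sum_i x_i^2\,\sigma_t(x^{(i)})=n\sigma_{t+1}-(t+2)\sigma_{t+2}.$$
Combining this with the first identity, applied to each $x^{(i)}$, gives
$$\sum_{i<j}(x_i^2+x_j^2)\,\sigma_t(x^{(ij)})=(N-1-t)\bigl(n\sigma_{t+1}-(t+2)\sigma_{t+2}\bigr).$$

These identities express the left sides of (10) and (11) as linear combinations of $\sigma_0,\dots,\sigma_N$, with coefficients depending only on $n$ and $k$. Since $\sigma_0=1$ and $\sigma_1=n$, it suffices to show that the coefficients of $\sigma_2,\dots,\sigma_N$ vanish.

**Step 4: proof of (10).** Here $N=k+1$, and the left side of (10) equals
$$\sum_{t=0}^{k-1}\Bigl[(t+1)!\,(k-t)A_t\bigl(n\sigma_{t+1}-(t+2)\sigma_{t+2}\bigr)+(t+2)!\,B_t\,\sigma_{t+2}\Bigr].$$
For $0\le t\le k-1$, the coefficient of $\sigma_{t+2}$ is
$$(t+2)!\,\bigl[n(k-t-1)A_{t+1}-(k-t)A_t+B_t\bigr],$$
which is zero by (13). So (10) holds, with $U=kn^2A_0$.

**Step 5: proof of (11).** Here $N=k$, so $\sigma_{k+1}=0$. The left side of (11) equals
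$$
\begin{aligned}
&\sum_{t=0}^{k-1}\frac{(t+1)!\,A_t}{2}\Bigl[(n+t+1)\sigma_{t+1}-(t+2)\sigma_{t+2}-2(k-t)\sigma_t\Bigr]\\
&\qquad+\sum_{t=0}^{k-1}2\,t!\,B_t\Bigl[(t+1)\sigma_{t+1}-(k-t)\sigma_t\Bigr].
\end{aligned}
$$
For $2\le t\le k$, the coefficient of $\sigma_t$ is $t!/2$ times
$$(n+t)A_{t-1}-A_{t-2}-2(k-t)(t+1)A_t+4B_{t-1}-4(k-t)B_t. \tag{14}$$
Put $d=k-t$, so that $0\le d\le k-2$. Then $A_{t-2}=y_{d+1}$, $A_{t-1}=y_d$ and $A_t=y_{d-1}$. By (13),
$$B_{t-1}=(d+1)y_d-nd\,y_{d-1},\qquad B_t=d\,y_{d-1}-n(d-1)y_{d-2}.$$
Therefore (14) equals
$$-y_{d+1}+(n+k+3d+4)y_d-2d(2n+k+d+1)y_{d-1}+4nd(d-1)y_{d-2},$$
which is zero by (12). ∎

*Example.* For $n=6$ and $k=3$ we get $P=174+26\sigma_1+6\sigma_2$, $Q=732+40\sigma_1+4\sigma_2$ and $U=18792$. Each of the size vectors $(4,1,1)$, $(3,2,1)$ and $(2,2,2)$ gives $D=4536$. The ratio $D/U=7/29$ equals $f_{6,4}/f_{6,3}=105/435$, as (15) below requires.

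## 4. Proofs of the main theorems

*Proof of Theorem 3.* Take $P,Q,U,D$ from Proposition 7. Let $F\in\mathcal F_{n,k}$ have components $T_1,\dots,T_k$, with vector of orders $x$. For $e\in E(T_i)$, define
$$w(F,e)=P(x^{(i)})\,\theta(T_i,e)+Q(x^{(i)}).$$
This is positive. It does not depend on the numbering of the components, because $P$ and $Q$ are symmetric. By (7), the sum of $w(F,e)$ over $e\in E(F)$ is the left side of (11), so it equals $D$.

Now let $F'\in\mathcal F_{n,k+1}$ have vector of component orders $x$. If $e$ joins its $i$th and $j$th components, then the components of $F'+e$ not containing $e$ have orders $x^{(ij)}$. By (8), the sum of $w(F'+e,e)$ over these $x_ix_j$ edges is
$$(x_i^2+x_j^2)\,P(x^{(ij)})+x_ix_j\,Q(x^{(ij)}).$$
By (10), summing over $i<j$ gives $U$.

Both $D$ and $U$ are non-empty sums of positive weights, so they are positive. ∎

Summing all the weights in two ways gives
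$$U f_{n,k+1}=D f_{n,k}. \tag{15}$$

*Proof of Theorem 1.* Fix $1\le k<n$. By (15), to prove (2) it suffices to show that
$$Ug_{k+1}\le Dg_k. \tag{16}$$

Suppose first that $\mathcal G\subseteq\mathcal F_n$. By bridge-addability, $(F',e)\mapsto(F'+e,e)$ maps the index set of the first double sum below injectively into that of the second. Hence
$$Ug_{k+1}=\sum_{F'\in\mathcal G\cap\mathcal F_{n,k+1}}\ \sum_e w(F'+e,e)\ \le\sum_{F\in\mathcal G\cap\mathcal F_{n,k}}\ \sum_{e\in E(F)}w(F,e)=Dg_k.$$

For general $\mathcal G$ we use the reduction of [2, Lemma 2.1], whose proof we include. Let $b(G)$ be the graph obtained from $G$ by deleting all bridges. Partition $\mathcal G$ into the sets $\mathcal G^H=\{G\in\mathcal G:b(G)=H\}$. Fix $H$, choose a spanning tree in each of its components, and let $F_H$ be their union. For $G\in\mathcal G^H$, let $\phi(G)$ consist of $F_H$ together with the bridges of $G$. This map has four properties.

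- The graph $\phi(G)$ is a forest. A cycle in it would be a cycle of $G$, so it would use no bridge of $G$ and would lie in $F_H$.
- The components of $\phi(G)$ and $G$ have the same vertex sets, since the ends of each edge of $H$ are joined by a path in $F_H$.
- The map $\phi$ is injective on $\mathcal G^H$, since $G=\phi(G)\cup H$.
- The image $\phi(\mathcal G^H)$ is bridge-addable. If $e$ joins two components of $\phi(G)$, then $G+e$ belongs to $\mathcal G$ and has the same cycles as $G$. So $G+e\in\mathcal G^H$ and $\phi(G+e)=\phi(G)+e$.

Thus (16) holds for each $\mathcal G^H$. Summing over $H$ proves (16) for $\mathcal G$, and hence (2).

Put $\delta_i=g_i/f_{n,i}$. Then
$$\Pr(\kappa(G)\le k)-\Pr(\kappa(F_n)\le k)=\frac{1}{|\mathcal G|\,f_n}\sum_{i\le k<j}f_{n,i}\,f_{n,j}\,(\delta_i-\delta_j).$$
Every term is non-negative by (2), which proves (3).

If equality holds in (3), then $\delta_1=\delta_n$. So all the $\delta_i$ are equal, and they are positive because $\mathcal G$ is non-empty. The only graph with $n$ components is the edgeless graph. It must therefore belong to $\mathcal G$, and every $\delta_i$ equals $1$. Bridge-addability now gives $\mathcal F_n\subseteq\mathcal G$, while $|\mathcal G|=\sum_i f_{n,i}=f_n$. Hence $\mathcal G=\mathcal F_n$. The converse is immediate. ∎

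## 5. Consequences

### Explicit bounds

*Proof of Corollary 2.* Part 1 is (16) with the constants (9).

For part 2 we need only expand $p_n$, which is a standard computation. The exponential generating function of forests is $\exp(\tau-\tau^2/2)$, where $\tau=ze^{\tau}$. Write $\psi(u)=(1-u)e^{u-u^2/2}=\sum_j c_ju^j$. Lagrange inversion gives
$$f_n=(n-1)!\,[u^{n-1}]\,\psi(u)e^{nu}=n^{n-1}\sum_{j\ge0}c_j\prod_{i=1}^{j}\Bigl(1-\frac in\Bigr).$$
Let $(j)_r$ denote the falling factorial. Uniformly in $j\ge0$,
$$\prod_{i=1}^{j}\Bigl(1-\frac in\Bigr)=1-\frac{j+\frac12(j)_2}{n}+\frac{(j)_2+\frac56(j)_3+\frac18(j)_4}{n^2}+O\Bigl(\frac{j^6}{n^3}\Bigr).$$
For $j\le n$ this follows from the Bonferroni inequalities. For $j>n$ the product is zero and the error term dominates the other terms.

Since $\psi$ is entire, $\sum_j|c_j|j^6$ is finite and $\sum_jc_j(j)_r=\psi^{(r)}(1)$. From $\psi(1+v)=-\sqrt e\,v\,e^{-v^2/2}$, the derivatives of orders $0,\dots,4$ at $1$ are $0,\,-\sqrt e,\,0,\,3\sqrt e,\,0$. Therefore
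$$f_n=\sqrt e\;n^{n-2}\Bigl(1+\frac5{2n}+O(n^{-2})\Bigr),$$
which gives part 2.

For part 3, the values $p_1,\dots,p_6$ are (see [11])
$$1,\quad\tfrac12,\quad\tfrac37,\quad\tfrac8{19},\quad\tfrac{125}{291},\quad\tfrac{1296}{2932}.$$
Their unique minimum is $p_4=8/19$.

Now let $n\ge7$. A forest with $k+1$ components can be extended by at least $k(n-k)$ different edges, and a forest with $k$ components has $n-k$ edges. Double counting gives $f_{n,k+1}\le f_{n,k}/k$, so $f_{n,k}\le f_{n,2}/(k-1)!$ for $k\ge2$. By (9) and (15),
$$\frac{f_{n,2}}{f_{n,1}}=\frac{(n-1)(n+6)}{2n^2}<\frac45,$$
because $3n^2-25n+30>0$ for $n\ge7$. Hence $1/p_n<1+\frac45(e-1)<\frac{19}{8}$. Part 3 now follows from Theorem 1 and its equality case. ∎

### Growing a uniform forest

For rooted forests, Pitman [15] gave a simple process that adds one edge at a time and is uniform at every step. For unrooted forests, Martin and Yeo [9, Section 6] used an approximate coupling in the critical window. Theorem 3 gives an exact coupling over the whole range.

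**Corollary 8.** *For every $n$ there is a Markov chain $X_0\subset X_1\subset\dots\subset X_{n-1}$ such that $X_m$ is uniformly distributed on the forests on $[n]$ with $m$ edges. Consequently, every family $\mathcal A\subseteq\mathcal F_n$ in which no member contains another satisfies*
$$\sum_{F\in\mathcal A}\frac{1}{f_{n,\kappa(F)}}\le1,\qquad\text{and hence}\qquad|\mathcal A|\le\max_k f_{n,k}.$$

*Proof.* Start with the edgeless graph. From $F'\in\mathcal F_{n,k+1}$, move to $F'+e$ with probability $w(F'+e,e)/U(n,k)$. If $F'$ is uniform, then each $F\in\mathcal F_{n,k}$ is reached with probability $D/(Uf_{n,k+1})$, which equals $1/f_{n,k}$ by (15).

The displayed sum is the expected number of members of $\mathcal A$ visited by the chain, and the chain visits at most one. ∎

### Non-uniform distributions

**Corollary 9.** *Let $\lambda>0$, and let $\mu$ be a probability distribution on graphs on $[n]$. Suppose that $\mu(G+e)\ge\lambda\,\mu(G)$ whenever $e$ joins two components of $G$. Let $\nu$ be the distribution on $\mathcal F_n$ with $\nu(F)$ proportional to $\lambda^{|E(F)|}$. Then $\mu(\kappa=k)/\nu(\kappa=k)$ is non-increasing in $k\in[n]$. In particular, $\mu(\kappa\le k)\ge\nu(\kappa\le k)$ for every $k$.*

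*Proof.* The function $h(G)=\lambda^{\kappa(G)}\mu(G)$ does not decrease when a bridge is added. So each set $\{G:h(G)>t\}$ is bridge-addable or empty, and in either case it satisfies (2). Integrating over $t>0$ shows that $\lambda^k\mu(\kappa=k)/f_{n,k}$ is non-increasing in $k$. Since $\nu(\kappa=k)$ is proportional to $\lambda^{-k}f_{n,k}$, the first claim follows. The second follows from it just as (3) follows from (2). ∎

For example, Corollary 9 applies to the random-cluster measure with parameters $0<p<1$ and $q>0$, conditioned on any non-empty bridge-addable class, with $\lambda=p/(q(1-p))$. Weighted bridge-addable classes were studied in [10].
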